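# Convex Geometry of Stable Systoles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the infimum of the volumes of Riemannian metrics on a closed oriented manifold for which prescribed cohomology classes, of degrees at least 2, contain calibrations. It equals the norm of the vector of intersection numbers, for an explicit finite-dimensional norm built from the unit comass ball. This gives a formula for the optimal constant in every stable systolic inequality without one-dimensional factors. For the quaternionic projective plane the constant is 14, and it is not attained. For a product of two spheres of distinct dimensions at least 2, it is the squared circumradius of the unit comass ball. For indefinite 4-manifolds it grows linearly with the second Betti number. We also determine which stable systolic inequalities hold on a given manifold, and deduce that the stable systolic category of a closed orientable manifold equals its real cup length.

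## 1. Introduction and Examples

Let $M$ be a closed connected oriented smooth manifold of dimension $n\ge 3$, with Betti numbers $b_m$. The *comass* of an $m$-form on a Euclidean space is its largest value on an orthonormal $m$-frame. The forms on $\mathbb R^n$ of comass at most 1 make up the *unit comass ball* $K_{m,n}$, the polar of the convex hull of the Grassmannian. Given a Riemannian metric $g$ on $M$, we call a smooth closed form a *calibration* if its comass is at most 1 at every point.

The *stable norm* $\|h\|$ of $h\in H_m(M;\mathbb R)$ is the infimum of the masses of real cycles in $h$. By Federer's duality theorem [F74],
$$\|h\|=\sup\bigl\{\langle[\varphi],h\rangle:\ \varphi \text{ is a calibration}\bigr\}.$$
The *stable systole* $\operatorname{stsys}_m(g)$ is the least stable norm of a non-zero element of the integer lattice in $H_m(M;\mathbb R)$.

Call $a=(a_1,\dots,a_n)\in\mathbb R_{\ge0}^n$ *admissible* if $\sum ma_m=n$ and $a_m=0$ whenever $b_m=0$. We study the constants
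$$\sigma(M;a)=\sup_g\frac{\prod_m\operatorname{stsys}_m(g)^{a_m}}{\operatorname{vol}(g)}.$$
If $n=rm$, we write $\sigma_m(M)$ for the supremum of $\operatorname{stsys}_m^r/\operatorname{vol}$.

The *type* of a cup product is the vector whose $m$-th entry counts its factors of degree $m$. Gromov proved that $\sigma(M;a)<\infty$ if $a$ is the type of a non-zero product in $H^n(M;\mathbb R)$, see Section 7.4 of [G83] and [BK03]. He also found that $\sigma_2(\mathbb CP^r)=r!$, with equality for the Fubini–Study metric [G99]. Few other optimal constants have been found, as three examples illustrate.

**(1.1) Example: The quaternionic projective plane.** The symmetric metric on $\mathbb HP^2$ has $\operatorname{stsys}_4^2/\operatorname{vol}=10/3$. Bangert, Katz, Shnider and Weinberger [BKSW09] discovered that it is not optimal and proved that
$$6\le\sigma_4(\mathbb HP^2)\le 14.$$
They showed that the value would be 14 if there were a closed manifold with holonomy $\mathrm{Spin}(7)$ and $b_4=1$. To our knowledge no such manifold is known, and the value has remained undetermined.

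**(1.2) Example: Products of spheres and long calibrations.** Let $R(m,n)$ be the largest Euclidean length of a form in $K_{m,n}$. The Hodge star preserves length and comass, so $R(m,n)=R(n-m,n)$. We have
$$\frac{c}{mn\ln(m+1)}\binom nm\ \le\ R(m,n)^2\ \le\ \frac1m\binom n{m-1}\tag{1.2.1}$$
with an absolute constant $c>0$. The lower bound is Theorem 4.1 of Barvinok and Blekherman [BB05]. The upper bound appears in [HK24]. To prove it, contract a form in $K_{m,n}$ with $m-1$ vectors of an orthonormal basis. The result has length at most 1, and we sum the squared lengths over all choices.

The longest forms in $K_{m,n}$ define the faces of the convex hull of the Grassmannian nearest to the origin. Barvinok and Blekherman asked whether such deep faces have a geometric meaning. Hebda and Katz [HK24] showed that on $S^m\times S^{n-m}$, for $m<n-m$,
$$\operatorname{stsys}_m\cdot\operatorname{stsys}_{n-m}\le R(m,n)^2\operatorname{vol}.\tag{1.2.2}$$
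Product metrics give the ratio 1, whereas $R(m,n)^2$ can be exponentially large in $n$.

**(1.3) Example: The middle dimension.** On a surface with $b_1=b$, the ratio $\operatorname{stsys}_1^2/\operatorname{area}$ is $O(b^{-1}\ln^2b)$, see [G96]. On a 4-manifold, harmonic forms give only $\sigma_2(M)=O(b_2)$, cf. [H86]. Katz [K03] studied a related conformal invariant, which bounds $\sigma_2$ from above up to a constant. For blow-ups of $\mathbb CP^2$, assuming surjectivity of the period map, he placed it between multiples of $\sqrt{b_2}$ and $b_2$. This does not decide whether $\sigma_2$ grows at all.

Our main result is Theorem 2.3. It computes, for any list of real cohomology classes of degrees at least 2, the infimum of the volumes of metrics in which all of them contain calibrations. The only obstructions turn out to be the pointwise ones coming from the comass balls.

In Section 3 we deduce a formula for $\sigma(M;a)$ whenever $a_1=0$. In particular, $\sigma_4(\mathbb HP^2)=14$, and (1.2.2) is sharp for all $2\le m<n-m$. In Section 4 we compute the middle-dimensional constant of every even-dimensional $M$ within a factor of 4, in terms of its intersection form. We also find all admissible $a$ with $\sigma(M;a)<\infty$, now allowing $a_1>0$. This identifies the stable systolic category with the cup length, which Dranishnikov and Rudyak [DR09] did for simply connected manifolds of dimension at most 7. We do not obtain exact constants when $a_1>0$.

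The topological tools are known. Transferring metrics by maps with controlled preimages goes back to Babenko [Ba92], and was applied to stable systoles in [BKSW09], [Br08] and [DR09]. The closest result is Brunnbauer's theorem [Br08] that $\sigma_m(M)$ depends only on the multilinear intersection form on $H^m(M)$. Our new step is to compare manifolds carrying arbitrary lists of classes, which need be neither independent nor spanning. A disjoint union of flat tori can then serve as a model for $M$, although its cohomology is much larger.

## 2. Approximation by Flat Tori

Fix degrees $m_1,\dots,m_s\in\{1,\dots,n\}$. Let $A$ be the set of $\alpha\in\mathbb Z_{\ge0}^s$ such that $\sum\alpha_im_i=n$ and $\alpha_i\le1$ for odd $m_i$. For a list $\varphi=(\varphi_1,\dots,\varphi_s)$ of constant forms of these degrees on $\mathbb R^n$, define $\mu(\varphi)\in\mathbb R^A$ by
$$\varphi_1^{\alpha_1}\wedge\dots\wedge\varphi_s^{\alpha_s}=\mu_\alpha(\varphi)\,dx_1\wedge\dots\wedge dx_n.$$
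Let
$$B=\operatorname{conv}\bigl(\mu(\varphi):\ \varphi_i\in K_{m_i,n}\text{ for all }i\bigr).$$
This set is compact. A reflection of $\mathbb R^n$ changes the sign of $\mu$, so $B=-B$.

Given $\alpha\in A$, split the coordinates into disjoint blocks, assigning $\alpha_i$ blocks of size $m_i$ to the index $i$. Let $\varphi_i$ be the sum of the volume forms of the blocks assigned to $i$. We call these the *block forms* of $\alpha$. They have comass at most $n$, and
$$\mu_\alpha(\varphi)=\pm\,\alpha_1!\cdots\alpha_s!,\qquad \mu_\beta(\varphi)=0\quad\text{for }\beta\ne\alpha.$$
Hence $B$ spans $\mathbb R^A$ and is the unit ball of a norm $\|\cdot\|_B$.

Let $N$ be a closed oriented $n$-manifold, possibly disconnected or empty. A *marking* of $N$ is a list $v=(v_1,\dots,v_s)$ with $v_i\in H^{m_i}(N;\mathbb R)$. Its intersection numbers
$$\mu_\alpha(N,v)=\bigl\langle v_1^{\alpha_1}\cdots v_s^{\alpha_s},[N]\bigr\rangle$$
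form a vector $\mu(N,v)\in\mathbb R^A$. Let $V(N,v)$ be the infimum of the volumes of metrics on $N$ in which every $v_i$ contains a calibration.

We need a fact about areas of maps. It is a case of a theorem of White [W84], and we include the proof, which is Hopf's cancellation argument. The *area* of a Lipschitz map is the integral of its Jacobian.

**(2.1) Lemma.** *Let $X\subset\mathbb R^d$ be a connected open set with a Riemannian metric, and let $N\subset X$ be a closed oriented $n$-dimensional submanifold. Let $f:M\to X$ be a continuous map which is surjective on fundamental groups and satisfies $f_*[M]=[N]$ in $H_n(X;\mathbb Z)$. Then, for every $\varepsilon>0$, the map $f$ is homotopic to a smooth map of area at most $\operatorname{vol}N+\varepsilon$.*

*Proof.* Triangulate $M$ and $X$ smoothly, with $N$ a subcomplex, and write $X^k$ for the $k$-skeleton. Call a map *standard* if there are finitely many disjoint closed $n$-simplices $D_j\subset M$, each mapped affinely onto an $n$-simplex of $X$, such that
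$$M'=M\setminus\bigcup_j\operatorname{int}D_j$$
is mapped into $X^{n-1}$.

We may assume that $f$ is standard. Indeed, take a simplicial approximation. Then, in each $n$-simplex of $X$, expand a smaller concentric simplex onto the whole and push the rest radially to the boundary. The images of the $D_j$, counted with signs, form a simplicial cycle $z(f)$ representing $f_*[M]$.

Let $\Delta$ be an $(n+1)$-simplex of $X$. On a small ball in $M'$, modify $f$ by running along a path in $X^{n-1}$ to $\Delta$ and wrapping once around $\partial\Delta$. This can be done keeping $f$ standard. It preserves the homotopy class and changes $z(f)$ by $\pm\partial\Delta$, with the sign of our choice. After finitely many such changes, $z(f)$ is the fundamental cycle of $N$.

Suppose that $D_1$ and $D_2$ cover the same simplex with opposite signs. Join their vertices lying over one vertex of that simplex by a path in $M'$. The image of the path is a loop in $X^{n-1}$. Since $n\ge3$, the homomorphism
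$$\pi_1(M')\longrightarrow\pi_1(X^{n-1})=\pi_1(X)$$
is onto. We can therefore choose the path so that this loop is contractible in $X^{n-1}$. Again because $n\ge3$, we can take the path to be an embedded arc meeting the $D_j$ only at its ends.

A thin regular neighborhood $E$ of the union of $D_1$, $D_2$ and the arc is a ball. In $\pi_n(X^n,X^{n-1})$, the class of $f|_E$ is a sum of two opposite elements. So $f|_E$ is homotopic, relative to $\partial E$, to a map into $X^{n-1}$. This removes $D_1$ and $D_2$. Repeating the step, we obtain a standard map covering each $n$-simplex of $N$ exactly once and no other $n$-simplex.

By relative simplicial approximation, make the map $M'\to X^{n-1}$ piecewise linear without changing it on $\partial M'$. Now $f$ is Lipschitz and its Jacobian vanishes almost everywhere on $M'$. Its area is therefore $\operatorname{vol}N$. Mollification gives smooth maps converging uniformly to $f$, whose derivatives are bounded and converge almost everywhere. These maps are eventually homotopic to $f$, and their areas tend to $\operatorname{vol}N$. $\square$

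**(2.2) Theorem.** *Let $u$ and $v$ be markings of $M$ and $N$ by rational classes, with*
$$\mu(M,u)=\mu(N,v).$$
*If classes of degree 1 occur, assume that those in $u$ form a basis of $H^1(M;\mathbb Z)$ and that those in $v$ are integral. Then $V(M,u)\le V(N,v)$.*

*Proof.* Let $b$ be the number of indices with $m_i=1$, and put
$$Y=T^b\times Y',\qquad Y'=\prod_{m_i\ge2}K(\mathbb Q,m_i).$$
Choose CW models of the Eilenberg–Mac Lane spaces with one vertex and no edges. Let $w_i$ be the tautological classes on $Y$. There are maps $f:M\to Y$ and $j:N\to Y$ with $f^*w_i=u_i$ and $j^*w_i=v_i$. By assumption, $f$ is surjective on fundamental groups.

The reduced integral homology groups of $Y'$ are rational vector spaces, and $H^*(Y;\mathbb Q)$ is the free graded-commutative algebra on the $w_i$, see [FHT01]. By the Künneth formula, $H_n(Y;\mathbb Z)$ is torsion-free. Its elements are thus determined by their pairings with the monomials $w^\alpha$, $\alpha\in A$. Consequently,
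$$f_*[M]=j_*[N]\quad\text{in }H_n(Y;\mathbb Z).\tag{2.2.1}$$

Replace $Y'$ by a finite subcomplex so large that both maps are still defined and (2.2.1) still holds. This subcomplex has no edges, so $f$ remains surjective on fundamental groups. Next, replace the resulting finite complex $Y$ by a homotopy equivalent open set $X\subset\mathbb R^d$ with $d>2n$. After a homotopy, $j$ is a smooth embedding, and we regard $N$ as a submanifold of $X$.

Take a metric $g_N$ on $N$ and calibrations $\varphi_i\in v_i$. Let $\pi:U\to N$ be a tubular neighborhood, and choose closed forms $\omega_i'$ on $X$ representing $w_i$. On $U$ we have $\pi^*\varphi_i-\omega_i'=d\eta_i$ for some forms $\eta_i$. Let $\chi$ be a cutoff function supported in $U$ and equal to 1 near $N$. Then
$$\omega_i=\omega_i'+d(\chi\eta_i)$$
represents $w_i$ and equals $\pi^*\varphi_i$ near $N$.

Choose a metric $G_0$ on $X$ which induces $g_N$ and makes $TN$ orthogonal to $\ker d\pi$ along $N$. At points of $N$, each $\omega_i$ has $G_0$-comass at most 1. So the continuous function
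$$\rho_0(x)=\max\Bigl\{1,\ \max_i\bigl(\operatorname{comass}_{G_0}\omega_i(x)\bigr)^{1/m_i}\Bigr\}$$
equals 1 on $N$. Choose a smooth $\rho$ with $\rho_0\le\rho\le\rho_0+\varepsilon$, and let $G=\rho^2G_0$. All the $\omega_i$ are calibrations for $G$, and
$$\operatorname{vol}_GN\le(1+\varepsilon)^n\operatorname{vol}(g_N).$$

By Lemma 2.1, $f$ is homotopic to a smooth map $F$ of $G$-area at most $\operatorname{vol}_GN+\varepsilon$. Fix a metric $g_0$ on $M$, and set
$$g_\delta=F^*G+\delta g_0,\qquad\delta>0.$$
The differential of $F:(M,g_\delta)\to(X,G)$ has norm at most 1. Hence $F^*\omega_i$ is a calibration for $g_\delta$, and it represents $u_i$. As $\delta\to0$, the volume of $g_\delta$ tends to the area of $F$. Thus
$$V(M,u)\le(1+\varepsilon)^n\operatorname{vol}(g_N)+\varepsilon.$$
Let $\varepsilon\to0$ and take the infimum over $g_N$. $\square$

We can now prove the main result.

**(2.3) Theorem.** *Let $M$ be a closed connected oriented manifold of dimension $n\ge3$. For every marking $u$ of $M$ by real classes of degrees at least 2,*
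$$V(M,u)=\|\mu(M,u)\|_B.$$

*Proof.* Suppose that $\varphi_i\in u_i$ are calibrations for $g$. At each $x\in M$, an oriented orthonormal frame gives a point $\mu(\varphi(x))\in B$, independent of the frame. Therefore
$$\mu(M,u)=\int_M\mu(\varphi(x))\,d\operatorname{vol}\ \in\ \operatorname{vol}(g)\,B.$$
This proves that $V(M,u)\ge\|\mu(M,u)\|_B$.

For the reverse inequality, suppose first that $u$ is rational. Take a rational $\lambda>\|\mu(M,u)\|_B$. Forms with rational coefficients are dense in each comass ball. The convex hull of the corresponding points $\mu(\varphi)$ is dense in $B$, so it contains the interior of $B$. Hence
$$\mu(M,u)=\sum_{k=1}^{l}t_k\,\mu(\varphi^{(k)}),\qquad t_k\ge0,\quad\sum_kt_k=\lambda,$$
where each $\varphi^{(k)}$ is a list of rational forms of comass at most 1. The possible weights form a non-empty rational polytope, so we may take the $t_k$ rational. Discard the zero weights.

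Let $N$ be the disjoint union of the flat tori
$$\mathbb R^n/(t_k\mathbb Z\times\mathbb Z^{n-1}).$$
On the $k$-th torus, the constant forms $\varphi_i^{(k)}$ are calibrations with rational periods. They define a rational marking $v$ with $\mu(N,v)=\mu(M,u)$ and $V(N,v)\le\lambda$. Theorem 2.2 gives $V(M,u)\le\lambda$, which settles the rational case.

Now let $u$ be real, and put $q=1+\max_m b_m$. Write each $u_i$ as a convex combination of $q$ rational classes within distance $\delta$ of $u_i$, in some fixed norm. These $qs$ classes form a marking $u^\delta$. Let $B'$ be the body associated with its degrees, which does not depend on $\delta$. Convex combinations of calibrations are calibrations, so
$$V(M,u)\le V(M,u^\delta)=\|\mu(M,u^\delta)\|_{B'}.$$
As $\delta\to0$, the right side tends to $\|\mu(M,\bar u)\|_{B'}$, where the bar means that each entry is repeated $q$ times. Repetition induces a linear map taking $\mu(M,u)$ to $\mu(M,\bar u)$ and every $\mu(\varphi)$ to $\mu(\bar\varphi)$. This map sends $B$ into $B'$. Hence $\|\mu(M,\bar u)\|_{B'}\le\|\mu(M,u)\|_B$. $\square$

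## 3. Optimal Constants

For a marking $u$ containing classes of degree $m$, put
$$s_m(u)=\inf_h\ \max_{i:\,m_i=m}|\langle u_i,h\rangle|,$$
where $h$ ranges over the non-zero elements of the integer lattice in $H_m(M;\mathbb R)$.

**(3.1) Corollary.** *If $a$ is admissible and $a_1=0$, then*
$$\sigma(M;a)=\sup_u\frac{\prod_m s_m(u)^{a_m}}{\|\mu(M,u)\|_B}.$$
*The supremum is over all markings by classes of degrees at least 2 such that $s_m(u)>0$ whenever $a_m>0$. A zero denominator gives the value $+\infty$.*

*Proof.* If every $u_i$ contains a calibration, then $\operatorname{stsys}_m\ge s_m(u)$. By Theorem 2.3, the left side is therefore at least the right side.

Conversely, fix $g$ and $\varepsilon>0$. In each degree with $a_m>0$, compactness of the unit sphere of the stable norm gives finitely many classes of calibrations with
$$\max_i|\langle u_i,h\rangle|\ge(1-\varepsilon)\|h\|\quad\text{for all }h.$$
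For the resulting marking, $s_m(u)\ge(1-\varepsilon)\operatorname{stsys}_m(g)$ and $\|\mu(M,u)\|_B\le\operatorname{vol}(g)$. $\square$

For even $m$, consider the *Wirtinger constant*
$$W(m,r)=\max\bigl\{|\varphi^r|:\ \varphi\in K_{m,rm}\bigr\}.$$

**(3.2) Corollary.** *Let $n=rm$ with $m$ even, and suppose that $b_m=1$. Let $u$ generate the integer lattice in $H^m(M;\mathbb R)$. Then*
$$\sigma_m(M)=\frac{W(m,r)}{|\langle u^r,[M]\rangle|}.$$

*Proof.* If $u$ contains a calibration, then $\operatorname{stsys}_m\ge1$. If $\operatorname{stsys}_m>1$, then $u$ contains a calibration. By scaling, $\sigma_m(M)=1/V(M,u)$. For the marking consisting of $u$ alone, $B=[-W(m,r),W(m,r)]$, and we apply Theorem 2.3. $\square$

We return to Example 1.1.

**(3.3) Theorem.** *Every closed connected oriented 8-manifold with $b_4=1$ has $\sigma_4=14$. In particular,*
$$\sigma_4(\mathbb HP^2)=\sigma_4(\mathbb CP^4)=14.$$
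*No smooth metric on $\mathbb HP^2$ attains this value.*

*Proof.* By (1.2.1), every $\varphi\in K_{4,8}$ satisfies
$$|\varphi\wedge\varphi|\le|\varphi|^2\le\frac14\binom83=14.$$
The Cayley form is self-dual, has comass 1 and has squared length 14, see [HL82]. So $W(4,2)=14$, as was shown in [BKSW09]. Poincaré duality gives $\langle u^2,[M]\rangle=\pm1$, and Corollary 3.2 applies.

Suppose that a metric on $\mathbb HP^2$ has $\operatorname{stsys}_4=1$ and volume $1/14$. Let $\eta$ be the harmonic form in $u$. For every $\varepsilon>0$ there is $\varphi_\varepsilon\in u$ of comass at most $1+\varepsilon$, and
$$1=\Bigl|\int\eta\wedge\eta\Bigr|\le\int|\eta|^2\le\int|\varphi_\varepsilon|^2\le(1+\varepsilon)^2.$$
Since $\varphi_\varepsilon-\eta$ is orthogonal to $\eta$, we get $\varphi_\varepsilon\to\eta$ in $L^2$. Hence $\eta$ has comass at most 1 and $|\eta|^2=14$ everywhere.

Equality in the proof of the upper bound (1.2.1) means that the contraction of $\eta$ with any orthonormal triple has length 1. Thus $\eta$ defines a three-fold vector cross product. By [BG67], it is the Cayley form in a suitable orthonormal frame at each point. Since $\eta$ is closed, this $\mathrm{Spin}(7)$-structure is torsion-free [Fe86]. A closed simply connected 8-manifold with such a structure has non-zero $\hat A$-genus, see Section 10.6 of [J00]. But $\mathbb HP^2$ is spin and admits positive scalar curvature, so its $\hat A$-genus vanishes by the Lichnerowicz theorem. $\square$

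Next we treat Example 1.2.

**(3.4) Theorem.** *Let $2\le m<n-m$. On $S^m\times S^{n-m}$,*
$$\sup_g\frac{\operatorname{stsys}_m(g)\operatorname{stsys}_{n-m}(g)}{\operatorname{vol}(g)}=R(m,n)^2.$$

*Proof.* Write $R=R(m,n)$. Let $u_1,u_2$ be the integral generators in degrees $m$ and $n-m$, with product 1. If $t_1u_1$ and $t_2u_2$ contain calibrations $\varphi$ and $\psi$, then
$$t_1t_2=\int\varphi\wedge\psi\le R^2\operatorname{vol}(g).\tag{3.4.1}$$
This proves the upper bound.

Choose $\xi\in K_{m,n}$ of length $R$. The point
$$\tfrac12\bigl(\mu(\xi,*\xi)-\mu(\xi,-{*\xi})\bigr)$$
belongs to $B$. Its coordinate indexed by $(1,1)$ is $R^2$. Any other index in $A$ has $\alpha_2=0$, and the corresponding coordinate cancels. This point is therefore $R^2\mu(M,u)$. By Theorem 2.3, $V(M,u)\le R^{-2}$, which proves the lower bound. $\square$

For instance, the constant of $S^3\times S^4$ is 7, and that of $S^2\times S^{n-2}$ is $\lfloor n/2\rfloor$ for $n\ge5$. These values of $R^2$ are listed in [HK24]. By (1.2.1), the constant is always $\binom nm$ up to a factor polynomial in $n$.

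*Remark.* Theorem 3.4 gives an answer to the question of Barvinok and Blekherman. The distance from the origin to the deepest face of the convex hull of the Grassmannian is $1/R$, so it determines an optimal systolic constant. Moreover, if (3.4.1) is an equality up to a factor $1-\varepsilon$, then the average of $|\varphi|$ is at least $(1-\varepsilon)R$. Nearly optimal metrics must therefore carry calibrations of nearly maximal length on most of their volume.

## 4. Two Further Applications

### The middle dimension

Let $n=2m$ with $m\ge2$, and let $b=b_m>0$. The intersection form $Q$ is unimodular on the integer lattice $L\subset H^m(M;\mathbb R)$. Call a scalar product *compatible* if
$$Q(x,y)=\langle x,Jy\rangle$$
for an orthogonal operator $J$. In that case $L$ has covolume 1, and Poincaré duality identifies it isometrically with the homology lattice in the dual Euclidean norm.

Let $\gamma(Q)$ be the supremum of $\min_{x\in L\setminus0}|x|^2$ over all compatible scalar products. Minkowski's theorem gives $\gamma(Q)\le b$.

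**(4.1) Theorem.** *With $R=R(m,2m)$, we have*
$$\tfrac14R^2\gamma(Q)\le\sigma_m(M)\le R^2\gamma(Q).$$

*Proof.* The upper bound is the usual argument with harmonic forms, cf. [H86]. The $L^2$ scalar product on harmonic $m$-forms is compatible. The class of a calibration has norm at most $R\sqrt{\operatorname{vol}(g)}$ in it. By duality, $\|h\|\le R\sqrt{\operatorname{vol}(g)}\,|h|$ for all homology classes $h$. Apply this to a shortest lattice vector.

For the lower bound, fix a compatible scalar product, and let $\lambda$ be the least length of a non-zero vector of $L$. Choose a marking $u$ by unit vectors, so dense in the unit sphere that $s_m(u)\ge(1-\varepsilon)\lambda$.

We use Grothendieck's inequality in its dual form, with Krivine's bound $K_G<2$ [Kr79]. It states that for finitely many unit vectors $x_i,y_j$ there are jointly distributed random signs $\theta_i,\tau_j$ with $\mathbb E\,\theta_i\tau_j=\frac12\langle x_i,y_j\rangle$. Taking $x_i=u_i$ and $y_j=Ju_j$, we get
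$$\mathbb E\,\theta_i\tau_j=\tfrac12Q(u_i,u_j).$$

Let $\xi\in K_{m,2m}$ have length $R$, and put
$$\varphi_i^\pm=\tfrac12(\theta_i\,\xi\pm\tau_i\,{*\xi})\in K_{m,2m}.$$
The point $\frac12\bigl(\mu(\varphi^+)-\mu(\varphi^-)\bigr)$ lies in $B$. Its coordinate for the product of the $i$-th and $j$-th entries is
$$\frac{R^2}4\bigl(\theta_i\tau_j+(-1)^m\theta_j\tau_i\bigr).$$
Since $Q(y,x)=(-1)^mQ(x,y)$, the expectation of this coordinate is $\frac14R^2Q(u_i,u_j)$. Hence $\|\mu(M,u)\|_B\le4/R^2$. Corollary 3.1 now gives $\sigma_m(M)\ge\frac14(1-\varepsilon)^2\lambda^2R^2$. $\square$

**(4.2) Lemma.** *If $Q$ is skew-symmetric, or symmetric and indefinite, then $\gamma(Q)\ge b/100$.*

*Proof.* In the skew-symmetric case, Buser and Sarnak [BS94] proved the stronger bound $\gamma(Q)\ge b/(2\pi e)$. In the symmetric case we average over lattices defined by self-dual codes, in the manner of the Minkowski–Hlawka theorem.

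An indefinite unimodular lattice is determined by its rank, signature and parity. It is an orthogonal sum of copies of $\langle\pm1\rangle$, the hyperbolic plane and $\pm E_8$, see Chapter II of [MH73]. So there is a compatible scalar product making $L$ a Euclidean orthogonal sum of copies of $\mathbb Z$ and $E_8$. Its non-zero vectors have length at least 1, and we may assume that $b\ge100$.

The covering radius of $L$ is at most $\sqrt b/2$, and the ball of radius $\sqrt b$ has volume at most $(2\pi e)^{b/2}<4.2^b$. Comparing volumes, we get
$$\#\bigl\{x\in L:\ |x|\le t\sqrt b\bigr\}\le(4.2\,t+2.1)^b.\tag{4.2.1}$$

Choose a prime $p$ with $b\le p\le2b$. Over the $p$-adic integers, $L$ is the orthogonal sum of $k$ hyperbolic planes, with isotropic bases $e_i,f_i$, and a lattice $L_0$ of rank at most 2. Let $C\subset L/p^2L$ be generated by the $e_i$ and $pL_0$. Then $|C|=p^b$, and $Q$ vanishes modulo $p^2$ on $C\times C$.

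For a uniformly random isometry $T$ of $(L/p^2L,Q)$, put
$$L_T=\tfrac1p\bigl\{x\in L:\ x\bmod p^2L\in TC\bigr\}.$$
This lattice has covolume 1 and $Q$ is integral on it, so it is unimodular. Since $pL\subset L_T\subset p^{-1}L$ and $p$ is odd, it has the same parity as $L$. Hence $(L_T,Q)\cong(L,Q)$. It suffices to find $T$ for which $L_T$ has no non-zero vector of length at most $\sqrt b/10$.

Let $q\in\{p,p^2\}$ and $x\in L\setminus pL$. The cubic $w\mapsto Q(w,w)Q(w,x)$ is a non-zero polynomial modulo $p$. Its value is therefore invertible for at least $(1-3/p)q^b$ elements $w\in L/qL$. The reflection in such a $w$ lifts to an isometry of $L/p^2L$, and the image of $x$ under it determines $w$ up to an invertible scalar. So the orbit of $x$ modulo $q$ has at least $q^{b-1}/2$ elements.

There are three kinds of non-zero vectors in $p^{-1}L$ to consider.

1. A vector $x/p$ with $x\in L\setminus pL$ lies in $L_T$ with probability at most $2|C|/p^{2b-2}=2p^{2-b}$.
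2. A vector $y\in L\setminus pL$ lies in $L_T$ only if $T^{-1}y$, modulo $p$, lies in the span of the $e_i$ and $L_0$. This span has dimension $b-k\le b/2+1$, so the probability is at most $2p^{2-b/2}$.
3. A non-zero vector of $pL$ has length at least $p>\sqrt b/10$.

By (4.2.1), the expected number of non-zero vectors of $L_T$ of length at most $\sqrt b/10$ is at most
$$2p^{2-b}(0.42\,p+2.1)^b+2p^{2-b/2}\,2.52^b\ \le\ 8b^2\bigl(0.45^b+0.26^b\bigr)<1.$$
Some $T$ therefore has the required property. $\square$

Under the assumptions of the lemma, $\sigma_m(M)$ equals $b_mR(m,2m)^2$ up to absolute constant factors. For the 4-manifolds of Example 1.3 we obtain a dichotomy.

**(4.3) Corollary.** *Let $M$ be a closed connected oriented smooth 4-manifold with $b_2>0$.*

1. *If $Q$ is indefinite, then $b_2/200\le\sigma_2(M)\le2b_2$.*
2. *If $Q$ is definite, then $\sigma_2(M)=2$.*

*Proof.* By (1.2.1), $R(2,4)^2\le2$, and the Kähler form $\omega$ gives equality. Part (1) follows from Theorem 4.1 and Lemma 4.2.

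For Part (2), orient $M$ so that $Q$ is positive definite. By Donaldson's theorem [D87], $L$ has a $Q$-orthonormal basis $u=(u_1,\dots,u_b)$. With independent uniform signs $\theta_i$,
$$\mathbb E\,\mu(\theta_1\omega,\dots,\theta_b\omega)=2\mu(M,u).$$
So $\|\mu(M,u)\|_B\le1/2$. As $s_2(u)=1$, we get $\sigma_2(M)\ge2$.

Conversely, let $h$ be the first vector of the dual basis. Every calibration $\varphi$ satisfies
$$\langle[\varphi],h\rangle^2\le\int_M\varphi\wedge\varphi\le2\operatorname{vol}(g).$$
Hence $\|h\|^2\le2\operatorname{vol}(g)$. $\square$

### The stable systolic category

We now allow all degrees, including 1. Let $P(M)\subset\mathbb R^n$ be the convex hull of the types of non-zero products in $H^n(M;\mathbb R)$ of classes of positive degrees.

**(4.4) Theorem.** *For admissible $a$, we have $\sigma(M;a)<\infty$ if and only if $a\in P(M)$.*

*Proof.* Gromov's theorem gives an inequality for each vertex of $P(M)$. Weighted geometric means of these inequalities give one for every point of $P(M)$.

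Suppose that $a\notin P(M)$. Choose $z\in\mathbb Z^n$ with
$$\langle z,a\rangle>\kappa:=\max_{y\in P(M)}\langle z,y\rangle.$$
Both $a$ and $P(M)$ lie in the hyperplane $\sum my_m=n$. Replacing $z_m$ by $z_m-mz_1$, we may assume that $z_1=0$.

Let $u$ consist of bases of the integer lattices in $H^m(M;\mathbb R)$ for $m=1,\dots,n$. For a positive integer $k$, let $u^{(k)}$ be obtained by multiplying the classes of degree $m$ by $2^{kz_m}$. Write $\mu^{(k)}=\mu(M,u^{(k)})$. Then
$$s_m(u^{(k)})=2^{kz_m}\quad(b_m>0),\qquad \sum_\alpha|\mu^{(k)}_\alpha|\le C\,2^{k\kappa},$$
where $C$ does not depend on $k$.

For each $\alpha$ with $\mu^{(k)}_\alpha\ne0$, put the block forms of $\alpha$ on a rectangular flat torus. Give one side the length $|\mu^{(k)}_\alpha|/(\alpha_1!\cdots\alpha_s!)$, and give all other sides the length 1. Choose the exceptional side in a block of size at least 2 if there is one. If there is none, its length is an integer, because $z_1=0$. In both cases all periods are rational and the periods of the 1-forms are integers. Orient the torus so that its only non-zero intersection number equals $\mu^{(k)}_\alpha$.

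The disjoint union of these tori is a marked manifold $(N,v)$ with $\mu(N,v)=\mu^{(k)}$. After all lengths are multiplied by $n$, the block forms become calibrations. By Theorem 2.2,
$$V(M,u^{(k)})\le n^nC\,2^{k\kappa}.$$
Consequently,
$$\sigma(M;a)\ge\frac{2^{k(\langle z,a\rangle-\kappa)}}{n^nC}.$$
The right side tends to infinity with $k$. $\square$

The *stable systolic category* of $M$ is the largest value of $\sum a_m$ over admissible integer vectors $a$ with $\sigma(M;a)<\infty$, see [DR09]. It is the stable version of an invariant introduced by Katz and Rudyak [KR06]. The *real cup length* is the largest number of real cohomology classes of positive degrees with non-zero product.

**(4.5) Corollary.** *The stable systolic category of a closed connected orientable manifold equals its real cup length.*

*Proof.* Let $n\ge3$. The linear function $\sum a_m$ attains its maximum on $P(M)$ at a vertex, and each vertex is the type of a non-zero product. By Theorem 4.4, the category is thus the largest number of factors in a non-zero product of degree $n$. By Poincaré duality, this is the cup length.

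For the circle and the 2-sphere, both invariants equal 1. For the other orientable surfaces, both equal 2 by Gromov's theorem. $\square$

## References

[Ba92] I. Babenko, Asymptotic invariants of smooth manifolds, *Izv. Ross. Akad. Nauk Ser. Mat.* 56 (1992), 707–751.

[BK03] V. Bangert and M. Katz, Stable systolic inequalities and cohomology products, *Comm. Pure Appl. Math.* 56 (2003), 979–997.

[BKSW09] V. Bangert, M. Katz, S. Shnider and S. Weinberger, $E_7$, Wirtinger inequalities, Cayley 4-form, and homotopy, *Duke Math. J.* 146 (2009), 35–70.

[BB05] A. Barvinok and G. Blekherman, Convex geometry of orbits, in *Combinatorial and Computational Geometry*, MSRI Publ. 52, 2005, 51–77.

[BG67] R. Brown and A. Gray, Vector cross products, *Comment. Math. Helv.* 42 (1967), 222–236.

[Br08] M. Brunnbauer, On manifolds satisfying stable systolic inequalities, *Math. Ann.* 342 (2008), 951–968.

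[BS94] P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus, *Invent. Math.* 117 (1994), 27–56.

[D87] S. Donaldson, The orientation of Yang–Mills moduli spaces and 4-manifold topology, *J. Differential Geom.* 26 (1987), 397–428.

[DR09] A. Dranishnikov and Yu. Rudyak, Stable systolic category of manifolds and the cup-length, *J. Fixed Point Theory Appl.* 6 (2009), 165–177.

[F74] H. Federer, Real flat chains, cochains and variational problems, *Indiana Univ. Math. J.* 24 (1974), 351–407.

[FHT01] Y. Félix, S. Halperin and J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[Fe86] M. Fernández, A classification of Riemannian manifolds with structure group Spin(7), *Ann. Mat. Pura Appl.* 143 (1986), 101–122.

[G83] M. Gromov, Filling Riemannian manifolds, *J. Differential Geom.* 18 (1983), 1–147.

[G96] M. Gromov, Systoles and intersystolic inequalities, in *Actes de la Table Ronde de Géométrie Différentielle*, Soc. Math. France, 1996, 291–362.

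[G99] M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999.

[HL82] R. Harvey and H. B. Lawson, Calibrated geometries, *Acta Math.* 148 (1982), 47–157.

[H86] J. Hebda, The collars of a Riemannian manifold and stable isosystolic inequalities, *Pacific J. Math.* 121 (1986), 339–356.

[HK24] J. Hebda and M. Katz, On comass and stable systolic inequalities, arXiv:2411.13966.

[J00] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press, 2000.

[K03] M. Katz, Four-manifold systoles and surjectivity of period map, *Comment. Math. Helv.* 78 (2003), 772–786.

[KR06] M. Katz and Yu. Rudyak, Lusternik–Schnirelmann category and systolic category of low-dimensional manifolds, *Comm. Pure Appl. Math.* 59 (2006), 1433–1456.

[Kr79] J.-L. Krivine, Constantes de Grothendieck et fonctions de type positif sur les sphères, *Adv. Math.* 31 (1979), 16–30.

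[MH73] J. Milnor and D. Husemoller, *Symmetric Bilinear Forms*, Springer, 1973.

[W84] B. White, Mappings that minimize area in their homotopy classes, *J. Differential Geom.* 20 (1984), 433–446.
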